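# Borromean Lagrangian tori

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that Lagrangian tori in dimension four can be linked like Borromean rings. There are infinitely many inequivalent links of three tori in $\mathbb R^4$ in which any two components can be separated by a Hamiltonian isotopy, and all three by a Lagrangian isotopy of arbitrarily small flux. The same happens in every closed symplectic four-manifold with rational symplectic class. We also obtain infinitely many Lagrangian torus knots in $S^2\times\Sigma_g$, $g\ge1$, which become standard in a threefold cover. Our invariant counts holomorphic pairs of pants.

# 1 Introduction

Lagrangian tori in four-manifolds are usually told apart by counting holomorphic discs [EP97; Via16], or by measuring the displacement energy of nearby tori. In [Sch25], Schmitz combines the second method with deformations of almost toric fibrations to produce many infinite families of Lagrangian knots. In this paper we exhibit knotting and linking which discs cannot detect. It is detected by **pairs of pants** with one boundary circle on each of three tori. There are three ingredients:

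- Proposition 2.3 shows that pairs of pants of minimal area give a symplectic invariant of links.
- Proposition 3.4 turns three curves on a surface without a common point into a Lagrangian link.
- Proposition 4.1 identifies the invariant of this link with a triple linking number of the curves.

These occupy Sections 2 to 4. In Section 5 we deduce the three theorems stated in Sections 1.1 to 1.3.

## 1.1 Lagrangian links in $\mathbb R^4$

Let $T(a,b)\subset\mathbb C^2=\mathbb R^4$ be the product of two round circles enclosing areas $a$ and $b$.

**Definition 1.1.** A **link** is a union $L=L_0\cup L_1\cup L_2$ of three disjoint Lagrangian tori. Two links are **equivalent** if a symplectomorphism maps one onto the other. As in [Sch25, Definition 1.5], they are **almost Hamiltonian isotopic** if they are joined by isotopies of links whose flux stays in an arbitrarily small neighbourhood of zero. A **split link** in $\mathbb R^4$ consists of translates of product tori which lie in round balls at mutual distance greater than $2$.

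**Theorem A.** *Let $a_i,b_i$, $i=0,1,2$, be positive integers such that $b_0=1$ and one of the $a_i$ is the sum of the other two. Let $L^0$ be a split link with components $T(a_i,b_i)$. There are a ball $\mathbb B\subset\mathbb R^4$ containing $L^0$ and links $L^1,L^2,\ldots\subset\mathbb B$ such that:*

1. *Any two components of $L^n$ are carried to the corresponding components of $L^0$ by a Hamiltonian isotopy supported in $\mathbb B$.*
2. *$L^n$ is almost Hamiltonian isotopic to $L^0$ inside $\mathbb B$.*
3. *No $L^n$ with $n\geq 1$ is equivalent to $L^0$, and the $L^n$ lie in infinitely many equivalence classes.*

**Example 1.2.** The components can be the monotone Clifford tori $T(1,1)$, $T(1,1)$, $T(2,2)$. They can also be three Hamiltonian images of the single torus $T(1,2)$.

By point 1, no invariant which involves one or two components at a time sees the linking. By point 2, neither does smooth topology.

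Here is the mechanism. Each torus is a product of a circle in a fibre plane and a curve in a base plane. The three circles bound a pair of pants, and the relation between the $a_i$ gives it area zero. If the three base curves passed through a common point, this pair of pants would be a holomorphic curve with boundary on the link, which is impossible. So triple points are forbidden, and the base curves cannot be untangled.

## 1.2 Links in closed manifolds

**Theorem B.** *Let $(X,\omega)$ be a closed symplectic four-manifold such that $\omega(\pi_2(X))$ is discrete. After rescaling by a suitable small factor, the links of Theorem A fit into a Darboux ball of $X$ and satisfy points 1 to 3 in $X$.*

## 1.3 Lagrangian knots

A connected torus can be linked with its own translates in a covering space. Let $\Sigma_g$ be a closed surface of genus $g\ge1$ and area $\Lambda>1$, and give $S^2$ area $3$. Let $T\subset S^2\times\Sigma_g$ be a product of two circles bounding discs of area $1$.

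**Theorem C.** *There are infinitely many Lagrangian tori $K\subset S^2\times\Sigma_g$, pairwise not related by a symplectomorphism, such that:*

1. *$K$ is Lagrangian isotopic to $T$.*
2. *In a threefold cover of $S^2\times\Sigma_g$, every lift of $K$ is mapped to a lift of $T$ by a symplectomorphism.*

Holomorphic discs lift to covers, so disc counts do not distinguish these tori. For $g=1$ the manifold has an almost toric fibration, but its base has no nodes, so the recipe of [Sch25, Section 4] produces no knots there.

## 1.4 Related work

Dimitroglou Rizell–Evans [DE14] and Côté [Côt20] use holomorphic discs to study the homological and smooth linking of pairs of Lagrangians. Mak–Smith [MS21] and Polterovich–Shelukhin [PS23] use symmetric products, and hence curves with several boundary circles, to find non-displaceable links in $S^2\times S^2$. Hind–Kerman [HK24] study tori with integral areas, and show that there is room for more of them than the product picture suggests. We know of no earlier example of Borromean linking of Lagrangians.

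Counting curves of minimal area goes back to [EP97]. The triple linking number of plane curves is due to Fenn–Taylor [FT79]. Our symplectic forms are a variant of Thurston's construction [Thu76], and the conformal maps of Section 4 are slit maps in the tradition of Koebe.

# 2 Counting pairs of pants

Let $(X,\omega)$ be either closed of dimension four or the standard $\mathbb R^4$, and let $L\subset X$ be a link.

**Definition 2.1.** The link $L$ is **integral** if every smooth map from a compact oriented surface of genus zero to $X$, sending the possibly empty boundary to $L$, has integer area. A class $A\in H_2(X,L;\mathbb Z)$ is **minimal** if it has area $1$ and Maslov index $0$, and $\partial A$ has a non-zero component in each $H_1(L_i)$.

An almost complex structure $J$ is **admissible** if it is tamed by $\omega$ and, for $X=\mathbb R^4$, takes values in a compact set of tame linear complex structures. The Cayley transform identifies the tame linear complex structures with a convex set. Hence two admissible structures are joined by a path of admissible structures, which for $\mathbb R^4$ takes values in one compact set. We only consider such paths.

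Let $\Pi$ be a pair of pants with boundary circles $\partial_0,\partial_1,\partial_2$. Its conformal structures, up to diffeomorphisms preserving each $\partial_i$, form a space $\mathcal T\cong\mathbb R^3$. None has a non-trivial automorphism preserving each $\partial_i$. Choose a smooth family of representatives $j_t$, $t\in\mathcal T$, and set

$$\mathcal M(A,J)=\{(t,u)\mid u:(\Pi,j_t)\to(X,J)\text{ holomorphic},\ u(\partial_i)\subset L_i,\ [u]=A\}.$$

**Lemma 2.2.** *Let $L$ be integral and let $J_s$, $s\in[0,1]$, be a path of admissible structures. The union of the spaces $\mathcal M(A,J_s)$ over all $s$ and all minimal classes $A$ is compact.*

*Proof.* By the monotonicity lemma [Sik94], all these curves lie in a compact subset of $X$. By Gromov compactness for bordered curves [IS00; Liu20], any sequence of them has a subsequence converging to a stable bordered curve of area $1$. The double of its domain is a nodal curve of arithmetic genus two.

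Every component of the limit has genus zero, so every non-constant component has positive integer area. Hence there is exactly one non-constant component. It has boundary on each of the three disjoint tori, because all three components of $\partial A$ are non-zero. Its double therefore has genus at least two.

It follows that this component is a pair of pants without self-nodes, and that the other components form trees of constant discs and spheres. There are no marked points, so stability excludes such trees. The limit is thus smooth, and the convergence is in $C^\infty$. $\square$

For minimal $A$, the space $\mathcal M(A,J)$ is the zero set of a Fredholm section $\bar\partial_J$ over the product of $\mathcal T$ with a Sobolev space of maps. The index is

$$2\chi(\Pi)+0+\dim\mathcal T=1 .$$

We use two standard facts.

- A framing of each $L_i$ orients the determinant line, naturally under isomorphisms of Cauchy–Riemann problems with framed boundary conditions [Sol06; Liu20]. Changing the framings multiplies the orientation by a sign depending only on $A$.
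- An oriented Fredholm section with compact zero set has arbitrarily small transverse perturbations with compact zero set. The resulting closed oriented manifold is unique up to oriented cobordism, also across homotopies whose total zero set is compact [CMS03].

Let $\mathcal M'$ be such a perturbation of $\mathcal M(A,J)$. It is a closed oriented one-manifold. Define $N(L,A)\in\mathbb Z_{\ge0}$ as the absolute value of the degree of

$$\mathrm{ev}:\mathcal M'\times\partial_0\to L_0,\qquad (t,u,p)\mapsto u(p).$$

Let $\nu(L)$ be the supremum of $N(L,A)$ over all orderings of the components and all minimal classes $A$. We set $\nu(L)=0$ if there is no minimal class.

**Proposition 2.3.** *Let $L$ be an integral link.*

1. *$N(L,A)$ does not depend on $J$. The number $\nu(L)$ is finite and is the same for equivalent links.*
2. *Let $x\in L_0$. Suppose that the linearization of $(\bar\partial_J,\mathrm{ev})$ is invertible at every $(t,u,p)\in\mathcal M(A,J)\times\partial_0$ with $u(p)=x$. Then $N(L,A)$ is the absolute value of the signed count of these triples.*
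3. *If $L\subset\mathbb R^4$ is split, then $\nu(L)=0$.*

*Proof.* Independence of $J$ follows from Lemma 2.2 and cobordism invariance. The lemma also shows that $\mathcal M(A,J)$ is empty for all but finitely many minimal $A$, so $\nu(L)$ is finite.

Symplectomorphisms of a closed manifold preserve admissibility, and so do compactly supported ones of $\mathbb R^4$. On any given ball, a symplectomorphism of $\mathbb R^4$ agrees with a compactly supported one, by the extension after restriction principle [Schl05]. This proves point 1.

Point 2 follows from compactness and the implicit function theorem.

For point 3, take the standard $J$. A curve joining the components passes through the centre of an open unit ball disjoint from $L$. Its area is then at least $\pi>1$, so the moduli spaces are empty. $\square$

# 3 From doodles to links

## 3.1 Doodles

**Definition 3.1.** An **$m$-doodle** on an oriented surface $S$ consists of three closed embedded discs $D_0,D_1,D_2$ with smooth boundaries $\gamma_0,\gamma_1,\gamma_2$ such that:

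- $\gamma_0\cap\gamma_1\cap\gamma_2=\emptyset$.
- $\gamma_1\cap\gamma_2\cap D_0$ consists of $m\geq1$ transverse crossings $q_1,\dots,q_m$, all of the same sign.
- Each $D_i$ contains an open set disjoint from the other two discs, and the three discs do not cover $S$.

**Example 3.2.** The usual Venn diagram of three round discs, coloured $0,1,2$, is a $1$-doodle. The sign of its crossing depends only on the cyclic order of the colours.

Place $n$ disjoint translates of it in $\mathbb R^2$. For each colour, join the $n$ discs into one disc by thin bands running outside the diagrams. For generic thin bands, no point outside the diagrams has all three colours. We get an $n$-doodle.

**Example 3.3.** Choose a surjection $\pi_1(\Sigma_g)\to\mathbb Z$ and reduce it modulo $3$. Let $S\to\Sigma_g$ be the associated threefold cover, with deck transformation $h$.

Choose $n$ disjoint small discs in $\Sigma_g$, and place the same Venn diagram in one lift of each. Transport the diagrams by $h$, raising the colours by one each time. This gives $3n$ diagrams with the same cyclic order. Join the discs of colour $0$ into one disc $D_0$ by thin bands outside the diagrams, along disjoint arcs whose projections to $\Sigma_g$ have only double points. The discs $D_i=h^i(D_0)$ form a $3n$-doodle.

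Given a doodle, orient $\gamma_1,\gamma_2$ so that the crossings $q_\mu$ are positive. Let $H\subset\hat{\mathbb C}$ be the open upper half-plane and $\bar H$ its closure in the Riemann sphere. Choose an orientation preserving diffeomorphism $\zeta$ from a neighbourhood of $D_0$ to a neighbourhood of $\bar H$, with $\zeta(D_0)=\bar H$, which has the following property:

> In a small box $Q_\mu\subset H$ around each $q_\mu$, the curve $\gamma_1$ is a horizontal segment pointing right, and $\gamma_2$ is a vertical segment pointing up.

Here and below we use $\zeta$ to identify $D_0$ with $\bar H$. Choose a complex structure $j$ on $S$ for which $\zeta$ is holomorphic near $D_0$. For $S=\mathbb R^2$, take it to be standard near infinity.

## 3.2 The symplectic form

Let $\Delta_0,\Delta_1,\Delta_2\subset\hat{\mathbb C}$ be the closed round discs of small radius $r$ centred at the cube roots of unity. Put $c_i=\partial\Delta_i$, and let $P$ be the closed pair of pants which they bound. We treat two cases together.

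- In the **planar case**, the doodle is that of Example 3.2 and $a_i,b_i$ are as in Theorem A. Let $a_k$ be the sum of the other two $a_i$. The fibre $F$ is $\hat{\mathbb C}$ minus the centre of $\Delta_k$, identified with $\mathbb C$ by a Möbius map.
- In the **ruled case**, the doodle is that of Example 3.3, all $a_i,b_i$ equal $1$, and $F=\hat{\mathbb C}$. The group $\mathbb Z_3$ acts freely on $F\times S$ by $(z,w)\mapsto(e^{2\pi i/3}z,h(w))$.

Let $J$ be the product complex structure on $F\times S$, and set

$$L_i=c_i\times\gamma_i,\qquad L=L_0\cup L_1\cup L_2 .$$

The tori are disjoint because the $c_i$ are. We keep $J$ and $L$ fixed and look for the symplectic form.

**Proposition 3.4.** *There are two-forms $\tau$ on $F$ and $\sigma$ on $S$, compactly supported one-forms $\beta_0,\beta_1,\beta_2$ on $F$, and a one-form $\theta$ on $F\times S$ such that:*

1. *The forms $\tau_l=\tau+d\beta_l$ and $\sigma$ are positive, and $\omega=\tau+\sigma+d\theta$ tames $J$.*
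2. *$\theta$ vanishes near $L$, and $\beta_l$ vanishes near $c_i$ for $i\ne l$.*
3. *$\int_P\tau=0$ and $\int_{D_i}\sigma=b_i$. If $\Delta_i\subset F$, then $\int_{\Delta_i}\tau=a_i$.*
4. *In the ruled case, $\omega,\tau,\sigma$ are $\mathbb Z_3$-invariant and $S$ has area $3\Lambda$.*
5. *In the planar case, $\tau$ and $\sigma$ are constant multiples of the Euclidean forms near infinity. There are open discs $U\subset F$ and $V\subset S$, of areas less than $a_k+1$ and $b_0+b_1+b_2+1$, such that $L\subset U\times V$. The $\beta_l$ are supported in $U$, and $\theta-\beta_0$ has compact support in $U\times V$.*

*Proof.* In the ruled case we make all choices equivariantly.

**The fibre.** Choose $\tau$ positive on the $\Delta_i$ with $\int_P\tau=0$. In the planar case take it Euclidean near infinity.

For each $l$, the open set $\Omega_l=(\operatorname{int}P\cup\Delta_l)\cap F$ is connected and contains $\{\tau\le0\}$. Its $\tau$-area is positive, possibly infinite. So there is a positive form $\tau_l$ such that $\tau_l-\tau$ has compact support in $\Omega_l$ and integral zero. Write $\tau_l-\tau=d\beta_l$ with $\beta_l$ compactly supported in $\Omega_l$. Then $\beta_l$ vanishes near the other two circles.

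**The base.** The doodle has no triple point, so the sets $S\setminus\gamma_l$ cover $S$. Let $\rho_0,\rho_1,\rho_2$ be a subordinate partition of unity, with $\rho_0=1$ near infinity in the planar case. Put

$$\theta=\rho_0\beta_0+\rho_1\beta_1+\rho_2\beta_2 .$$

Near $L_i$ we have $\rho_i=0$, and $\beta_l=0$ for $l\neq i$. This gives point 2.

For an area form $\sigma$ on $S$ and a tangent vector $v=(v_F,v_S)$,

$$\omega(v,Jv)=\sum_l\rho_l\,\tau_l(v_F,iv_F)+\sigma(v_S,jv_S)+\sum_l(d\rho_l\wedge\beta_l)(v,Jv).$$

The last sum has compact support and is bounded by a constant times $|v_F||v_S|$. On that support the first sum is at least a positive constant times $|v_F|^2$. So $\omega$ tames $J$ once $\sigma$ is large enough. Fix such a $\sigma$, a multiple of the Euclidean form near infinity in the planar case. In that case also fix discs $U,V$ containing the compact sets listed in point 5.

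**The areas.** Points 1 and 2, and the condition $\int_P\tau=0$, persist if we add a non-negative form to $\sigma$, or add to $\tau$ a non-negative form supported inside the $\Delta_i$.

Let $C$ be large. Add bumps inside the discs $\Delta_i\subset F$ so that their areas become $Ca_i$. Add a bump in the part of each $D_i$ which misses the other two discs, so that its area becomes $Cb_i$. In the ruled case, add bumps outside the doodle so that $S$ has area $3\Lambda C$. This is possible for large $C$ because $\Lambda>1$.

Finally divide all forms by $C$. As $C\to\infty$, the areas of $U$ and $V$ tend to $a_k$ and $b_0+b_1+b_2$. $\square$

Near $L$ the form $\omega$ equals $\tau+\sigma$, so $L$ is a Lagrangian link. The classes $c_i$ and $\gamma_i$ generate $H_1(L_i)$ and bound discs of areas $a_i$ and $b_i$. For the outer circle $c_k$ in the planar case, this uses $\int_P\tau=0$. In the ruled case, spheres have area in $3\mathbb Z$. Capping off boundary loops by discs shows that $L$ is integral in both cases.

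# 4 Slit maps

Let $w_0:P\to D_0$ be a smooth map which sends $c_0$ diffeomorphically to $\gamma_0$, respecting the boundary orientations, and sends $c_1\cup c_2$ to the point $q_1$. Let $A\in H_2(F\times S,L)$ be the class of $(\mathrm{id},w_0)$.

Since $\theta$ vanishes near $L$, the area of $A$ is $\int_P\tau+\int_{D_0}\sigma=1$. Its Maslov index is $2\chi(P)+2=0$. Its boundary winds once around each $c_i$. So $A$ is minimal.

In the planar case, Section 5.1 identifies $(F\times S,\omega)$ with $\mathbb R^4$ in such a way that $J$ is admissible. Hence $N(L,A)$ is defined in both cases.

**Proposition 4.1.** *For an $m$-doodle and sufficiently small $r$, we have $N(L,A)=m$.*

The bound on $r$ depends only on the doodle and on $\zeta$, so $r$ can be fixed before $\omega$ is chosen. The proof needs two lemmas. Holomorphic maps on $P$ are understood to be smooth up to the boundary.

**Lemma 4.2.** *There is a function $d(r)$, tending to $0$ with $r$, with the following property. Let $w:P\to\bar H$ be holomorphic and injective on $\operatorname{int}P$, with $w(c_0)\subset\partial H$. Then $w(c_1\cup c_2)$ is a subset of $H$ of hyperbolic diameter at most $d(r)$.*

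*Proof.* Let $R\subset P$ be the open annulus between $c_0$ and a concentric circle $c'$ of fixed radius. Its modulus tends to infinity as $r\to0$.

The Jordan curve $w(c')$ bounds a closed disc $E\subset H$. The set $w(R)$ misses $\partial E$ and accumulates at $\partial H$, so it lies in $H\setminus E$. The map $w:R\to H\setminus E$ is proper and injective, hence a conformal equivalence.

By injectivity, $w$ maps the rest of $\operatorname{int}P$ into $E$, and so $w(c_1\cup c_2)\subset E$. By Grötzsch's theorem [Ahl73], the hyperbolic diameter of $E$ tends to zero as the modulus of $H\setminus E$ tends to infinity. $\square$

Fix $z_0\in c_0$. Let $\mathcal V$ be the real vector space of holomorphic functions on $P\setminus\{z_0\}$ which have at most a simple pole at $z_0$, are real on $c_0$, have constant imaginary part on $c_1$, and have constant real part on $c_2$.

**Lemma 4.3.** *We have $\mathcal V=\{\lambda f+s\mid \lambda,s\in\mathbb R\}$, where $f:P\to\bar H$ has a pole at $z_0$, is injective on $\operatorname{int}P$, and satisfies $\operatorname{Im}f|_{c_1}>0$.*

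*Proof.* Allowing the pole gives a linear boundary condition of Maslov index $1$. By the Riemann–Roch theorem [MS12, Theorem C.1.10], the problem in which both constants are zero has index $\chi(P)+1=0$. Freeing the two constants raises the index to $2$, so $\dim\mathcal V\ge2$.

An element without a pole maps each boundary circle into a line. By the argument principle it takes no value outside these lines, so it is a real constant. The residue at $z_0$ is confined to a real line. Hence $\dim\mathcal V=2$.

Take $f\in\mathcal V$ with a pole, and choose its sign so that it maps interior points near $z_0$ to $H$. The loops $f(c_1)$ and $f(c_2)$ are contractible within their lines. So the number of preimages of a point off the three lines depends only on whether the point lies in the upper or the lower half-plane. Looking near $\infty$, these numbers are $1$ and $0$.

Since $f$ is open, it maps $\operatorname{int}P$ injectively into $H$. The last claim follows from Lemma 4.2. $\square$

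*Proof of Proposition 4.1.* Choose $r$ so small that every subset $Y\subset H$ of hyperbolic diameter at most $d(r)$ satisfies:

(a) If $Y$ meets $\gamma_1$ and $\gamma_2$, then $Y$ lies in one of the boxes $Q_\mu$.

(b) If $Y$ meets the horizontal line and the vertical line through $q_\mu$, then $Y\subset Q_\mu$.

Condition (b) clearly holds for small $d(r)$. For (a), note that hyperbolically small sets are small in the compact disc $D_0$. So they can only meet both curves near a point of $\gamma_1\cap\gamma_2\cap D_0$. As there is no triple point, this is one of the $q_\mu$.

We apply Proposition 2.3 (2) at the point $x=(z_0,\infty)\in L_0$, where $\infty\in\partial H=\gamma_0$.

**The solutions.** Let $u=(z,w)$ be a curve in class $A$ with $u(p)=x$. The class determines the local degrees of both projections.

The map $z$ has degree $1$ over $\operatorname{int}P$ and degree $0$ outside $P$. It is therefore a biholomorphism onto $P$. We use it to identify the domain with $P$, and then $p=z_0$.

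The map $w$ has degree $1$ over $D_0$ and degree $0$ outside. It therefore maps $\operatorname{int}P$ injectively into $H$. By reflection across $c_0$, it has a simple pole at $z_0$ and no other pole.

By Lemma 4.2 and (a), the set $w(c_1\cup c_2)$ lies in a box $Q_\mu$. Hence $w=\lambda f+s$, where

$$\lambda\operatorname{Im}f|_{c_1}=\operatorname{Im}q_\mu,\qquad \lambda\operatorname{Re}f|_{c_2}+s=\operatorname{Re}q_\mu. \tag{1}$$

Conversely, for each $\mu$ the system (1) has exactly one solution, and it has $\lambda>0$. By Lemma 4.2 and (b), the map $w=\lambda f+s$ sends $c_1\cup c_2$ into $Q_\mu$, so it satisfies the boundary conditions. Thus there are exactly $m$ solutions.

**Regularity.** The linearization of $(\bar\partial_J,\mathrm{ev})$ has index $1+1-2=0$, so it suffices to show that it is injective. Let $(\delta t,\xi_F,\xi_S,\delta p)$ lie in its kernel.

The fibre component of the equation says that the variation $\delta t$ of the conformal structure is induced by the vector field $\xi_F$, which is tangent to $\partial P$. So $\delta t=0$. Then $\xi_F$ is an infinitesimal automorphism of $P$ and vanishes. The point constraint gives $\delta p=0$.

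Now $\xi_S$ is holomorphic and vanishes at $z_0$. Write $\xi_S=\varphi\,\partial_\zeta$. Since $\partial_\zeta$ has a double zero at $\infty$, the function $\varphi$ has at most a simple pole at $z_0$. It is real on $c_0\cup c_1$ and imaginary on $c_2$.

So $\varphi=\lambda f+s$ by Lemma 4.3. The condition on $c_1$ forces $\lambda=0$, and the condition on $c_2$ then forces $s=0$.

**Signs.** Any two solutions differ by a map $\zeta\mapsto\lambda\zeta+s$ with $\lambda>0$. This map fixes $\infty$ and preserves the oriented directions of $\gamma_0$, and of $\gamma_1,\gamma_2$ in the boxes. Its derivative therefore identifies the two linearized problems, including the point constraints and the product framings of the $L_i$. So all $m$ solutions have the same sign. $\square$

# 5 Proofs of the theorems

## 5.1 Links in $\mathbb R^4$

*Proof of Theorem A.* Apply Sections 3 and 4 in the planar case to the $n$-doodle of Example 3.2.

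**Identification with $\mathbb R^4$.** Let $\mathcal C$ be the convex set of one-forms $\eta$ on $F\times S$ with the following properties:

- $\omega_\eta=\tau+\sigma+d\eta$ tames $J$.
- $\eta$ is supported in $U'\times S$ for some compact $U'\subset U$.
- Outside $F\times V'$, for some compact $V'\subset V$, the form $\eta$ is pulled back from $F$.

This set contains $\theta$ and the $\beta_l$. Apply Moser's method to the segment from $\eta$ to $\beta_0$. The Moser vector field vanishes outside $U'\times S$. Outside $F\times V'$ it is tangent to $F$ and independent of the point of $S$. So its flow exists and preserves $U\times V$.

We obtain symplectomorphisms

$$\Phi_\eta:(F\times S,\omega_\eta)\to(F\times S,\tau_0+\sigma),$$

depending smoothly on $\eta$. If $\eta$ is pulled back from $F$, then $\Phi_\eta$ has the form $\phi\times\mathrm{id}$. The map $\Phi_\theta$ has compact support.

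Identify $(F,\tau_0)$ and $(S,\sigma)$ with the standard plane, by maps which are radial near infinity and send $U,V$ to centred round discs. The target of $\Phi_\eta$ is now the standard $\mathbb R^4$, and $(\Phi_\theta)_*J$ is admissible. Define

$$L^n=\Phi_\theta(L).$$

This link lies in $U\times V$, a polydisc of size bounded independently of $n$.

**Untying products.** Consider two or three product tori $c_i'\times\gamma_i'\subset U\times V$ whose circles $c_i'$ are disjoint. We can move the curves $\gamma_i'$ independently of each other, through curves of constant enclosed area, to round circles far apart. After that we can move the $c_i'$ independently to round circles in the same way.

This is an isotopy of disjoint tori with zero flux, so it extends to a Hamiltonian isotopy. It ends at a split link. A ball $\mathbb B$ depending only on the $a_i,b_i$ and on $L^0$ leaves enough room for it.

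**Point 1.** Let $\{i,i',l\}=\{0,1,2\}$ and put $\eta_t=(1-t)\theta+t\beta_l\in\mathcal C$. Each $\eta_t$ vanishes near $L_i\cup L_{i'}$. So these two tori are Lagrangian for $\omega_{\eta_t}$, with constant area classes.

Hence $\Phi_{\eta_t}(L_i\cup L_{i'})$ is an isotopy with zero flux in $U\times V$. It ends at a pair of product tori with disjoint first factors, which we untie as above.

**Point 2.** For small $\varepsilon>0$, choose a one-form $\beta$ with compact support in $U$ such that $\tau+d\beta$ is positive, gives area $\varepsilon$ to $P$, and gives area $a_i$ to $\Delta_i$ for $i\ne k$. The area $\varepsilon$ is taken from $\Delta_k\cap U$.

Put $\eta_t=(1-t)\theta+t\beta\in\mathcal C$. All three tori are Lagrangian for $\omega_{\eta_t}$. The only period which changes is that of $c_k$, and it grows by $t\varepsilon$.

The isotopy $\Phi_{\eta_t}(L)$ ends at a product link with disjoint first factors. Untie it, and then shrink the enlarged circle back to area $a_k$. The flux has size at most $\varepsilon$ throughout.

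**Point 3.** By Propositions 2.3 and 4.1, we have $\nu(L^0)=0$ and $n\le\nu(L^n)<\infty$. So $\nu$ takes infinitely many values on the $L^n$. $\square$

*Remark* 5.1. The untying step explains the condition on the areas. Suppose that $a_k$ exceeds the sum of the other two $a_i$. Then the three circles fit disjointly into the standard plane, and the product link over any doodle is Hamiltonian isotopic to a split link.

## 5.2 Links in closed manifolds

*Proof of Theorem B.* Choose $\lambda>0$ with $\omega(\pi_2(X))\subset\lambda\mathbb Z$. Take it so small that the closed $2$-neighbourhood of $\mathbb B$ embeds symplectically into $(X,\omega/\lambda)$. The links $L^n$ are integral in this manifold. Points 1 and 2 hold because the isotopies take place in $\mathbb B$.

Extend the standard complex structure from this neighbourhood to a tame almost complex structure on $X$. By monotonicity, a curve of area $1$ with boundary in $\mathbb B$ stays in the $1$-neighbourhood of $\mathbb B$, both in $X$ and in $\mathbb R^4$.

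The moduli spaces in $X$ and in $\mathbb R^4$ therefore agree. So $\nu(L^n)$ has the same value in both, and point 3 follows. $\square$

## 5.3 Knots in ruled surfaces

*Proof of Theorem C.* Apply Sections 3 and 4 in the ruled case to the $3n$-doodle of Example 3.3. The group $\mathbb Z_3$ acts freely and symplectically on $(F\times S,\omega)$ and permutes the $L_i$ cyclically. So $L$ descends to a single embedded Lagrangian torus $K_n$ in $X=(F\times S)/\mathbb Z_3$.

**The ambient manifold.** Let $\tau'$ be the round form of area $3$ on $F$. The forms $(1-t)\omega+t(\tau'+\sigma)$ are invariant and cohomologous, they tame $J$, and $L$ is Lagrangian for each of them. By Moser's theorem on $X$, we may replace $\omega$ by $\tau'+\sigma$, at the cost of moving $K_n$ by a Lagrangian isotopy.

Next shrink $\gamma_0$ to a small circle. The image of $c_0\times\gamma_0$ in $X$ stays embedded and Lagrangian, because the $c_i$ are disjoint.

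The cover $S$ comes from an integral cohomology class. So there is a map $\vartheta:S\to\mathbb R/2\pi\mathbb Z$ with $\vartheta\circ h=\vartheta+2\pi/3$, and we may take it constant near the small circle. The map

$$(z,w)\mapsto(e^{-i\vartheta(w)}z,[w])$$

identifies $X$ with $S^2\times\Sigma_g$. It takes $\tau'+\sigma$ to $\tau'+\sigma+dG\wedge d\vartheta$, where $G$ is a moment map for the rotations of $S^2$.

The forms $\tau'+\sigma+t\,dG\wedge d\vartheta$ are cohomologous and all have the same square. A second application of Moser's theorem therefore identifies $X$ with the product $S^2\times\Sigma_g$ of areas $3$ and $\Lambda$. It fixes our torus, which is now a product of two contractible circles and hence Lagrangian isotopic to $T$. This proves point 1.

**The lifts.** On the cover $(F\times S,\omega)$, the one-forms $(1-t)\theta+t\beta_1$ vanish near $L_0$. Moser's method gives a symplectomorphism to $(F\times S,\tau_1+\sigma)$ which fixes $L_0$.

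There, $L_0$ is a product of two circles bounding discs of area $1$, in surfaces of areas $3$ and $3\Lambda$. So it is symplectomorphic to a lift of $T$. The other lifts are images of $L_0$ under deck transformations. This proves point 2.

**Distinguishing the tori.** The torus $K_n$ is null-homotopic in $X$, and all its discs have integer area. Its preimage in any connected threefold cover of $X$ is therefore an integral link.

There are only finitely many such covers. Let $\bar\nu(K_n)$ be the maximum of $\nu$ over these links. It is finite, and symplectomorphisms of $X$ preserve it. By Proposition 4.1, $\bar\nu(K_n)\ge3n$. So a subsequence of the $K_n$ is pairwise not related by symplectomorphisms. $\square$

# 6 Some open questions

## 6.1 More components

*Question* 6.1. For $k\ge4$, is there a union of $k$ disjoint Lagrangian tori in $\mathbb R^4$ which cannot be split by a Hamiltonian isotopy, although any $k-1$ of them can?

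## 6.2 Completeness

*Question* 6.2. Is the equivalence class of the link built from a planar doodle determined by the areas and the triple linking number of the doodle?

## 6.3 Recurrence

Lagrangian Poincaré recurrence fails in all closed non-monotone toric four-manifolds [Sch25, Theorem B]. Our results do not settle the monotone case. Pairs of pants restrict how disjoint tori can be moved, but we have not been able to use them to bound how many there are.

*Question* 6.3. Can a bounded domain in $\mathbb R^4$ contain infinitely many disjoint Hamiltonian images of $T(1,1)$?
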